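\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\Rrr}{{\mathbb R}}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[The toric $g$-vector of a simple polytope counts chains]
{The toric g-vector of a simple polytope counts chains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the entries of the toric $g$-vector of every simple polytope
count the chains in an explicit poset. This vector is therefore the face
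vector of a flag and balanced simplicial complex. As a corollary we obtain the
Kruskal--Katona conjecture of Ehrenborg, Hetyei and Readdy, with no hypothesis
on the $\gamma$-vector, and Stanley's $M$-sequence conjecture for simple
polytopes. For arbitrary polytopes we prove the sharp inequality
$(k+1) \cdot g_{k+1} \leq (g_{1}+k) \cdot g_{k}$. We also establish Stanley's
conjecture for all $n$-dimensional polytopes with at most $n+4$ vertices.
\end{abstract}

\maketitle

\section{Introduction}

When Stanley introduced the toric $g$-vector in 1987, he predicted that it
obeys the same inequalities as the $g$-vector of a simplicial
polytope~\cite[Conjecture~4.2]{Stanley_toric}. For polytopes his prediction
reads as follows.

\begin{conjecture}[Stanley]
\label{conjecture_Stanley}
The toric $g$-vector of every convex polytope is an $M$-sequence.
\end{conjecture}

Karu~\cite{Karu} proved that the entries are nonnegative. The nonlinear
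inequalities have remained open, since intersection cohomology carries no ring
structure. Apart from the simplicial case, Braden's survey~\cite{Braden} records
two pieces of evidence: Bayer's bound $g_{k} \leq \binom{g_{1}+k-1}{k}$
from~\cite{Bayer}, and Kalai's theorem that $g_{k}=0$ implies $g_{k+1}=0$.
Bayer's bound settles the conjecture up to dimension $5$. For related results on
nonpolytopal spheres, see~\cite{Billera_Nevo}.

Ehrenborg, Hetyei and Readdy~\cite{EHR} expanded the toric $g$-vector of a
simple polytope in terms of its $\gamma$-vector. They deduced combinatorial
interpretations for the cyclohedron and for the chordal nestohedra, and they
singled out the following as their main open
problem~\cite[Conjecture~1.1]{EHR}.

\begin{conjecture}[Ehrenborg--Hetyei--Readdy]
\label{conjecture_EHR}
Let $P$ be a simple polytope. If the Kruskal--Katona inequalities hold for the
$\gamma$-vector of $P$, then they hold for the toric $g$-vector of $P$.
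\end{conjecture}

The case of the cube goes back to Billera, Chan and
Liu~\cite{Billera_Chan_Liu}. Progress since~\cite{EHR} has come from
real-rootedness. Xiao~\cite{Xiao} proved that the polynomial contributed by each
entry of the $\gamma$-vector is real-rooted. Alexandersson~\cite{Alexandersson}
proved that the toric $g$-polynomial itself is real-rooted whenever the
$\gamma$-vector is nonnegative. By a theorem of Bell and
Skandera~\cite{Bell_Skandera}, the toric $g$-vector is then an $M$-sequence.
Bell and Skandera also asked whether a real-rooted polynomial with positive
integer coefficients and constant term~$1$ always counts the faces of a
simplicial complex; this circle of questions is the subject of the recent
preprint~\cite{Bell_Skandera_balanced}. An affirmative answer, combined with
Alexandersson's theorem, yields Conjecture~\ref{conjecture_EHR}. This approach
cannot reach all simple polytopes, because their toric $g$-vectors need not even
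be unimodal; see Example~\ref{example_not_unimodal}.

Our main result, Theorem~\ref{theorem_chains}, gives a combinatorial
interpretation of the toric $g$-vector of {\em every} simple polytope. The entry
$g_{k}$ is the number of $k$-element chains in a poset built from a rooted tree.
Hence the conclusion of Conjecture~\ref{conjecture_EHR} holds with no assumption
on the $\gamma$-vector, the simplicial complex can be taken flag and balanced,
and Conjecture~\ref{conjecture_Stanley} holds for all simple polytopes.

We then turn to arbitrary polytopes. We do not settle
Conjecture~\ref{conjecture_Stanley} in full, but we prove two parts of it.
Theorem~\ref{theorem_growth} states that every polytope satisfies
\begin{align}
\label{equation_growth}
(k+1) \cdot g_{k+1} & \leq (g_{1}+k) \cdot g_{k}
\quad \text{for all $k \geq 0$.}
\end{align}
This inequality is sharp, and it contains the theorems of both Bayer and Kalai.
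Theorem~\ref{theorem_few_vertices} states that the conjecture holds for all
$n$-dimensional polytopes with at most $n+4$ vertices.

We proceed as follows. Section~\ref{section_preliminaries} collects the known
results that we use, notably a formula of Hetyei and the relative
$g$-polynomials of Braden and MacPherson. Simple polytopes are treated in
Section~\ref{section_chains}. In Section~\ref{section_growth} we
derive~\eqref{equation_growth} from an identity of Kalai.
Section~\ref{section_few_vertices} deals with polytopes having few vertices, and
Section~\ref{section_concluding} describes what remains open.

\section{Preliminaries}
\label{section_preliminaries}

\subsection{The toric $g$-vector}

The faces of a polytope $P$ include the empty face and $P$ itself. We write
$\rho(P) = \dim P + 1$, and we let $f_{i}(P)$ be the number of $i$-dimensional
faces. For a face $F \leq P$, the quotient $P/F$ is a polytope whose face lattice
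is the interval $[F,P]$. Thus $P/\emptyset = P$ and $P/P = \emptyset$.

The {\em toric $g$-polynomial} $g(P,x) = \sum_{k} g_{k}(P) \cdot x^{k}$ is
defined by $g(\emptyset,x)=1$ and, for $P$ nonempty, by the two conditions
$\deg g(P,x) < \rho(P)/2$ and
\begin{align}
\label{equation_definition}
x^{\rho(P)} \cdot g(P,1/x)
& =
\sum_{F \leq P} g(F,x) \cdot (x-1)^{\rho(P)-\rho(F)} .
\end{align}
These conditions determine $g(P,x)$ from the polynomials of the proper faces;
see~\cite[Section~2]{Stanley_toric}. Equivalently, when $\dim P = n$, the
{\em toric $g$-vector} $(g_{0}, \ldots, g_{\lfloor n/2 \rfloor})$ lists the first
differences of the coefficients of the palindromic {\em toric $h$-polynomial}
\begin{align}
\label{equation_toric_h}
\sum_{F < P} g(F,x) \cdot (x-1)^{n-\rho(F)} .
\end{align}
We set $g_{k}=0$ for $k<0$ and for $k>n/2$. We have $g_{0}=1$ and
$g_{1} = f_{0}-n-1$, and a pyramid has the same toric $g$-polynomial as its base.
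All the entries $g_{k}(P)$ are nonnegative~\cite{Karu}.

\subsection{Face vectors and $M$-sequences}

The {\em face vector} of a simplicial complex has as its $k$th entry the number
of faces with $k$ elements, for $k \geq 0$. The Kruskal--Katona inequalities
characterize these vectors. A complex is {\em flag} if its minimal nonfaces have
two elements. It is {\em balanced} if its vertices can be colored, using as many
colors as there are elements in a largest face, so that no face repeats a color.

A sequence $(1,c_{1},c_{2},\ldots)$ is an {\em $M$-sequence} if some set of
monomials that is closed under taking divisors has exactly $c_{k}$ members of
degree $k$ for all $k$. Using squarefree monomials, we see that every face vector
is an $M$-sequence.

Order the monomials of degree $k$ in the variables $y_{0},y_{1},\ldots$ by
letting $m$ precede $m'$ if the last variable in which their exponents differ has
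the smaller exponent in $m$. The {\em shadow} $\partial A$ of a set $A$ of such
monomials is the set of their divisors of degree $k-1$. Let $\partial_{k}(c)$ be
the size of the shadow of the initial segment of size $c$. For the next theorem
see~\cite[Section~8.5]{Ziegler}.

\begin{theorem}[Macaulay]
\label{theorem_Macaulay}
The shadow of an initial segment is an initial segment, and every finite set $A$
of monomials of degree $k$ satisfies $|\partial A| \geq \partial_{k}(|A|)$. A
sequence $(1,c_{1},c_{2},\ldots)$ of nonnegative integers is an $M$-sequence if
and only if $\partial_{k+1}(c_{k+1}) \leq c_{k}$ for all $k \geq 1$.
\end{theorem}

The $h$-vector of a triangulated $(n-1)$-dimensional sphere $\Delta$ is given by
$\sum_{i} h_{i} \cdot x^{n-i} = \sum_{\tau \in \Delta} (x-1)^{n-|\tau|}$. The
following is due to Stanley~\cite{Stanley_g} for boundaries of simplicial
polytopes, and to Adiprasito~\cite{Adiprasito} and Papadakis and
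Petrotou~\cite{Papadakis_Petrotou} in general; see also~\cite{Karu_Xiao}.

\begin{theorem}[The $g$-theorem]
\label{theorem_g}
For a triangulated $(n-1)$-dimensional sphere, the sequence
$(h_{0}, h_{1}-h_{0}, \ldots, h_{\lfloor n/2 \rfloor}-h_{\lfloor n/2 \rfloor-1})$
is an $M$-sequence.
\end{theorem}

\subsection{Lattice paths and simple polytopes}

A word in the letters $U$ and $D$ is a {\em ballot word} if no prefix contains
more letters $D$ than letters $U$. A {\em peak} is a factor $UD$. For
$0 \leq i \leq n/2$ let $C(n,i,x)$ be the generating polynomial, by number of
peaks, of the ballot words with $n-i$ letters $U$ and $i$ letters $D$. Then
$C(n,0,x)=1$, and for $i \geq 1$ we have
\begin{align}
\label{equation_C}
C(n,i,x)
& =
\sum_{k=1}^{i} \frac{n+1-2i}{k} \cdot \binom{n-i}{k-1} \cdot \binom{i-1}{k-1}
\cdot x^{k} .
\end{align}
This reading of the coefficients is due to Krattenthaler;
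see~\cite[Remark~6.12]{Hetyei} and~\cite[Section~3]{EHR}.

Let $P$ be a simple $n$-dimensional polytope, and let $(h_{0},\ldots,h_{n})$ be
the $h$-vector of the boundary of its simplicial dual. Throughout we write
$a_{0}=1$ and $a_{i} = h_{i}-h_{i-1}$ for $1 \leq i \leq n/2$. We use Hetyei's
formula~\cite[Corollary~6.9]{Hetyei} in the form given
in~\cite[Lemma~3.1]{EHR}.

\begin{lemma}[Hetyei]
\label{lemma_Hetyei}
Every simple $n$-dimensional polytope $P$ satisfies
\begin{align*}
g(P,x) & = \sum_{i=0}^{\lfloor n/2 \rfloor} a_{i} \cdot C(n,i,x) .
\end{align*}
\end{lemma}

\subsection{Relative $g$-polynomials}

Fix a face $E$ of a polytope $P$. Braden and
MacPherson~\cite[Section~2]{Braden_MacPherson} define the {\em relative
$g$-polynomials} $g(F,E,x)$, for $E \leq F \leq P$, by the recursion
\begin{align}
\label{equation_relative}
g(F,x) & = \sum_{E \leq G \leq F} g(G,E,x) \cdot g(F/G,x) .
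\end{align}

\begin{theorem}[Braden--MacPherson]
\label{theorem_BM}
The relative $g$-polynomials have nonnegative coefficients. In particular,
$g_{k}(P/E) \leq g_{k}(P)$ for all $k$.
\end{theorem}

The proof in~\cite{Braden_MacPherson} is for rational polytopes. It carries over
to all polytopes by~\cite{BBFK,Bressler_Lunts} and~\cite{Karu}. Since the
extension is often stated only for a corollary, we recall the argument in the
language of~\cite[Section~2]{Braden}.

\begin{proof}
Let ${}_{G}\mathcal{L}$ be the combinatorial intersection cohomology sheaf
associated with the face $G$, on the fan of faces of the cone over $P$. For
$F \geq G$ its stalk at $F$ is a free module whose generators are counted by
$g(F/G,x)$; see~\cite[Theorem~2.4(b)]{Braden}. Let $\mathcal{L}'$ agree with
${}_{\emptyset}\mathcal{L}$ at the faces containing $E$ and have zero stalks
elsewhere. The faces containing $E$ are closed under intersection. Hence a
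section of $\mathcal{L}'$ on the boundary of a face $F \geq E$ is a section of
the flabby sheaf ${}_{\emptyset}\mathcal{L}$ on a subfan, and it extends to $F$.
Thus $\mathcal{L}'$ is flabby and locally free.
By~\cite[Theorem~2.3]{Braden} it is a direct sum of shifted copies of the sheaves
${}_{G}\mathcal{L}$ with $G \geq E$. Counting the generators of each stalk shows
that the graded multiplicities of the summands solve~\eqref{equation_relative}.
This gives the first assertion. For the second, take $F=P$
in~\eqref{equation_relative} and keep only the term $G=E$.
\end{proof}

\section{The toric $g$-vector of a simple polytope in terms of chains}
\label{section_chains}

The {\em depth} $d(t)$ of a node $t$ in a rooted tree is its distance from the
root. The {\em height} of the tree is the largest depth of a node.

\begin{definition}
Let $T$ be a finite rooted tree of height at most $n/2$. The poset $Q(T,n)$
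consists of the pairs $(t,u)$, where $t$ is a node other than the root and $u$ is
an integer with $d(t) \leq u \leq n-d(t)$. We set $(s,u) < (t,v)$ if $s$ is a
proper ancestor of $t$ and $u<v$.
\end{definition}

\begin{lemma}
\label{lemma_chains}
Let $t$ be a node of $T$ of depth $i \geq 1$. The number of $k$-element chains in
$Q(T,n)$ whose largest element has first coordinate $t$ is the coefficient of
$x^{k}$ in $C(n,i,x)$.
\end{lemma}
\begin{proof}
Consider a chain $(t_{1},u_{1}) < \cdots < (t_{k},u_{k})$ with $t_{k}=t$, and put
$d_{j} = d(t_{j})$. The node $t$ has exactly one ancestor of each smaller depth.
Hence the chain is determined by the two sequences
\begin{align*}
0 & < d_{1} < \cdots < d_{k} = i ,
&
0 & < u_{1} < \cdots < u_{k} \leq n-i ,
\end{align*}
which satisfy $d_{j} \leq u_{j}$ for all $j$. Conversely, any two such sequences
come from a chain, since the remaining requirement $u_{j} \leq n-d_{j}$ follows
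from $u_{j} \leq n-i$. Assign to these sequences the word
\begin{align*}
U^{u_{1}} D^{d_{1}} \cdot U^{u_{2}-u_{1}} D^{d_{2}-d_{1}} \cdots
U^{u_{k}-u_{k-1}} D^{d_{k}-d_{k-1}} \cdot U^{n-i-u_{k}} .
\end{align*}
It has $n-i$ letters $U$, $i$ letters $D$ and exactly $k$ peaks. The inequalities
$d_{j} \leq u_{j}$ say precisely that it is a ballot word. Every ballot word with
these parameters begins with $U$, so it factors in this way uniquely. Thus the
assignment is a bijection.
\end{proof}

\begin{theorem}
\label{theorem_chains}
Let $P$ be a simple $n$-dimensional polytope. There is a rooted tree $T$ of
height at most $n/2$ having $a_{i}$ nodes of depth $i$ for $0 \leq i \leq n/2$.
For any such tree and every $k \geq 0$, the entry $g_{k}(P)$ of the toric
$g$-vector is the number of $k$-element chains in the poset $Q(T,n)$.
\end{theorem}
\begin{proof}
By Theorem~\ref{theorem_g} the numbers $a_{i}$ form an $M$-sequence. In
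particular they are nonnegative, and $a_{i}>0$ implies $a_{i-1}>0$. We may
therefore build $T$ one level at a time. Now group the nonempty chains of
$Q(T,n)$ by the first coordinate of their largest element. By
Lemma~\ref{lemma_chains}, each node of depth $i \geq 1$ contributes $C(n,i,x)$ to
the generating polynomial of the chains. The empty chain contributes
$1 = a_{0} \cdot C(n,0,x)$. The total is $g(P,x)$ by Lemma~\ref{lemma_Hetyei}.
\end{proof}

\begin{corollary}
\label{corollary_flag}
The toric $g$-vector of every simple polytope is the face vector of a flag and
balanced simplicial complex. In particular, Conjecture~\ref{conjecture_EHR} is
true, and Conjecture~\ref{conjecture_Stanley} is true for simple polytopes.
\end{corollary}
\begin{proof}
The chains of $Q(T,n)$ form a simplicial complex. It is flag, since pairwise
comparable elements form a chain. Let $m$ be the height of $T$. Coloring the
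element $(t,u)$ by $d(t)$ uses $m$ colors and repeats no color on a chain. If
$t_{1},\ldots,t_{m}$ are the nonroot nodes on a path from the root to a node of
depth $m$, then $(t_{1},1) < \cdots < (t_{m},m)$ is a chain. Hence the complex is
balanced.
\end{proof}

It follows that the toric $g$-vector of a simple polytope also satisfies the
inequalities of Frankl, F\"uredi and Kalai~\cite{FFK} for colored complexes,
which strengthen those of Kruskal and Katona.

\begin{remark}
{\em
The $g$-theorem enters only through the existence of the tree. When the
$\gamma$-vector is nonnegative, as in Conjecture~\ref{conjecture_EHR}, it is not
needed. Indeed, the defining relation
$\sum_{i} h_{i} \cdot x^{i} = \sum_{j} \gamma_{j} \cdot x^{j} \cdot (1+x)^{n-2j}$
and $\gamma_{0}=1$ then give $a_{i} \geq \binom{n}{i}-\binom{n}{i-1} > 0$ for
$1 \leq i \leq n/2$.
}
\end{remark}

\begin{example}
{\em
The $6$-dimensional associahedron has $(a_{0},\ldots,a_{3}) = (1,20,84,70)$. The
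poset $Q(T,6)$ has $5 \cdot 20 + 3 \cdot 84 + 70 = 422$ elements. It has
$6 \cdot 84 + 3 \cdot 70 = 714$ chains with two elements and $70$ chains with
three elements. This agrees with~\cite[Table~1]{EHR}.
}
\end{example}

\begin{example}
\label{example_not_unimodal}
{\em
For the product of two $m$-dimensional simplices we have $n=2m$ and $a_{i}=1$ for
$0 \leq i \leq m$, so the tree is a path. For $i \geq 1$ the coefficient of
$x^{k}$ in~\eqref{equation_C} equals
\begin{align*}
\binom{i}{k} \cdot \binom{n-i}{k} - \binom{i-1}{k} \cdot \binom{n-i+1}{k} .
\end{align*}
Hence the sum in Lemma~\ref{lemma_Hetyei} telescopes to $g_{k} = \binom{m}{k}^{2}$.
Truncating a vertex increases $a_{1}$ by one and fixes the other $a_{i}$, so it
adds $n-1$ isolated elements to the poset. Taking $m=6$ and performing $18$
truncations, we obtain a simple polytope with toric $g$-vector
$(1,234,225,400,225,36,1)$. This vector is not unimodal, so the toric
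$g$-polynomial is not real-rooted.
}
\end{example}

\section{An inequality for all polytopes}
\label{section_growth}

We start from the identity behind Kalai's theorem that $g_{k}=0$ implies
$g_{k+1}=0$; see the appendix of~\cite{Braden}. For completeness we include a
proof.

\begin{proposition}[Kalai]
\label{proposition_Kalai}
For an $n$-dimensional polytope $P$ and $k \geq 0$ we have
\begin{align*}
(k+1) \cdot g_{k+1}(P) + (n+1-k) \cdot g_{k}(P)
& =
\sum_{i \geq 0} \: \sum_{\substack{F \leq P \\ \dim F = 2i}}
(i+1) \cdot g_{i}(F) \cdot g_{k-i}(P/F) .
\end{align*}
\end{proposition}
\begin{proof}
Define a polynomial $\omega(P,x)$ for each polytope $P$ by the recursion
\begin{align}
\label{equation_omega}
x \cdot (1-x) \cdot g'(P,x) + \rho(P) \cdot x \cdot g(P,x)
& =
\sum_{F \leq P} \omega(F,x) \cdot g(P/F,x) .
\end{align}
Note that $\omega(\emptyset,x)=0$. We claim that
$\omega(P,x) = (i+1) \cdot g_{i}(P) \cdot x^{i+1}$ when $\dim P = 2i$, and that
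$\omega(P,x)=0$ when $\dim P$ is odd. The proposition then follows by taking the
coefficient of $x^{k+1}$ in~\eqref{equation_omega}.

First we show by induction that $\deg \omega(P,x) \leq (\rho(P)+1)/2$. The
left-hand side of~\eqref{equation_omega} obeys this bound. A term on the
right-hand side with $F<P$ has degree at most
\begin{align*}
\frac{\rho(F)+1}{2} + \frac{\rho(P)-\rho(F)-1}{2} & = \frac{\rho(P)}{2} ,
\end{align*}
and the bound follows. Moreover, when $\dim P = 2i$, the coefficient of $x^{i+1}$
in $\omega(P,x)$ is that of the left-hand side, namely
$(-i+2i+1) \cdot g_{i}(P) = (i+1) \cdot g_{i}(P)$. To prove the claim it remains
to show the symmetry
\begin{align}
\label{equation_symmetry}
x^{\rho(P)+1} \cdot \omega(P,1/x) & = \omega(P,x) ,
\end{align}
for then only a term of degree exactly $(\rho(P)+1)/2$ can be nonzero.

We work in the incidence algebra of the face lattice of $P$ over the field
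$\Rrr(x)$. Let $\zeta$ be the zeta function. Let
$\alpha \longmapsto \alpha^{\varepsilon}$ be the automorphism that multiplies the
value on the interval $[E,F]$ by $(-1)^{\rho(F/E)}$. Let $H(x)$ and $\Omega(x)$
be the elements whose values on $[E,F]$ are, respectively,
\begin{align*}
\frac{g(F/E,x)}{(1-x)^{\rho(F/E)}}
\qquad \text{and} \qquad
\frac{\omega(F/E,x)}{(1-x)^{\rho(F/E)+1}} .
\end{align*}
Both $\zeta$ and $H$ are invertible. Applied to all the quotients $F/E$,
equations~\eqref{equation_definition} and~\eqref{equation_omega} become
\begin{align*}
H(1/x) & = H^{\varepsilon}(x) \cdot \zeta ,
&
\Omega(x) & = x \cdot H'(x) \cdot H(x)^{-1} .
\end{align*}
Differentiating the first equation gives
$x^{-1} \cdot H'(1/x) = -x \cdot (H')^{\varepsilon}(x) \cdot \zeta$. Therefore
\begin{align*}
\Omega(1/x)
& =
-x \cdot (H')^{\varepsilon}(x) \cdot \zeta \cdot \zeta^{-1} \cdot
H^{\varepsilon}(x)^{-1}
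=
-\Omega^{\varepsilon}(x) .
\end{align*}
Evaluating on the interval $[\emptyset,P]$ and multiplying by
$(x-1)^{\rho(P)+1}$ yields~\eqref{equation_symmetry}.
\end{proof}

Our observation is that the products in Kalai's identity can be bounded
simultaneously for all the faces through a given vertex.

\begin{lemma}
\label{lemma_vertex}
For every vertex $v$ of a polytope $P$ and $k \geq 0$ we have
\begin{align*}
g_{k}(P)
& \geq
\sum_{i \geq 0} \: \sum_{\substack{v \leq F \leq P \\ \dim F = 2i}}
g_{i}(F) \cdot g_{k-i}(P/F) .
\end{align*}
\end{lemma}
\begin{proof}
Let $G$ be a face containing $v$. By~\eqref{equation_relative} and
Theorem~\ref{theorem_BM}, the coefficients of $g(G,v,x)$ lie between zero and
those of $g(G,x)$. Hence $\deg g(G,v,x) \leq (\dim G)/2$. Now let $F$ be a face
of dimension $2i$ containing $v$. For $v \leq G < F$, the product
$g(G,v,x) \cdot g(F/G,x)$ has degree at most
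\begin{align*}
\frac{\dim G}{2} + \frac{2i-\dim G-1}{2} & < i .
\end{align*}
Comparing coefficients in~\eqref{equation_relative}, we conclude that the
coefficient of $x^{i}$ in $g(F,v,x)$ equals $g_{i}(F)$. Finally, take the
coefficient of $x^{k}$ in
\begin{align*}
g(P,x) & = \sum_{v \leq F \leq P} g(F,v,x) \cdot g(P/F,x) .
\end{align*}
We obtain a sum of nonnegative terms, and these include all the terms on the
right-hand side of the lemma.
\end{proof}

\begin{theorem}
\label{theorem_growth}
Let $P$ be a nonempty polytope with toric $g$-vector $(g_{0},g_{1},\ldots)$. For
all $k \geq 0$ we have
\begin{align*}
(g_{1}+k) \cdot g_{k} - (k+1) \cdot g_{k+1}
& \geq
\sum_{i \geq 1} \: \sum_{\substack{F \leq P \\ \dim F = 2i}}
(f_{0}(F)-i-1) \cdot g_{i}(F) \cdot g_{k-i}(P/F)
\geq 0 .
\end{align*}
\end{theorem}
\begin{proof}
Let $n = \dim P$. Summing Lemma~\ref{lemma_vertex} over all the vertices of $P$
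gives
\begin{align*}
f_{0}(P) \cdot g_{k}
& \geq
\sum_{i \geq 0} \: \sum_{\substack{F \leq P \\ \dim F = 2i}}
f_{0}(F) \cdot g_{i}(F) \cdot g_{k-i}(P/F) .
\end{align*}
Subtract the identity of Proposition~\ref{proposition_Kalai} and use
$f_{0}(P)-n-1 = g_{1}$. The terms with $i=0$ cancel, and we obtain the first
inequality. The second holds because a face of dimension $2i$ has at least $2i+1$
vertices.
\end{proof}

\begin{corollary}
\label{corollary_ratio}
For every polytope that is not a simplex, the ratios
$g_{k} \big/ \binom{g_{1}+k-1}{k}$ are weakly decreasing in $k$.
\end{corollary}
\begin{proof}
Use~\eqref{equation_growth} and
$(k+1) \cdot \binom{g_{1}+k}{k+1} = (g_{1}+k) \cdot \binom{g_{1}+k-1}{k}$.
\end{proof}

Bayer's bound states that these ratios are at most $1$, and Kalai's theorem
states that they stay zero once they are zero. Both follow from the corollary.
For an $n$-dimensional cyclic polytope the ratios equal $1$ for $k \leq n/2$, so
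equality holds in~\eqref{equation_growth} whenever $k+1 \leq n/2$.

\begin{remark}
{\em
Inequality~\eqref{equation_growth} is one of the consequences that
Conjecture~\ref{conjecture_Stanley} predicts. Take a set of monomials in $g_{1}$
variables that is closed under taking divisors. Count the pairs $(m,y)$, where
$m$ has degree $k$, $y$ is a variable and $m \cdot y$ lies in the set, weighting
each pair by the exponent of $y$ in $m \cdot y$. Each monomial of degree $k+1$
accounts for weight exactly $k+1$, and each monomial of degree $k$ for weight at
most $g_{1}+k$.
}
\end{remark}

\section{Polytopes with few vertices}
\label{section_few_vertices}

We prove Conjecture~\ref{conjecture_Stanley} for polytopes with few vertices by
separating two situations. A large facet leads to a recursion, whereas a polytope
with only small facets can be compared with a triangulated sphere.

\begin{proposition}
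\label{proposition_two_vertices}
Suppose that a facet $F$ of a polytope $P$ contains all the vertices of $P$
except two, $u$ and $v$. Then $e = \conv(u,v)$ is an edge of $P$ and
\begin{align*}
g(P,x) & = g(F,x) + x \cdot g(P/e,x) .
\end{align*}
\end{proposition}
\begin{proof}
We use induction on $n = \dim P$, and we identify each face with the cone over it
in $\Rrr^{n+1}$. Let $W$ be the linear span of $F$. Rescale $u$ and $v$ by
positive factors so that $p = u-v$ lies in $W$. A linear functional on
$\Rrr^{n+1}$ is specified by its restriction $\varphi$ to $W$ and its value $t$
at $u$. Its value at $v$ is then $t-\varphi(p)$. It is nonnegative on $P$ exactly
when $\varphi$ is nonnegative on $F$ and $t \geq \max(0,\varphi(p))$.

For a face $G \leq F$, let $N_{G}$ be the set of functionals on $W$ that are
nonnegative on $F$ and vanish on $F$ exactly along $G$. This is a relatively open
convex cone. Hence the set $I_{G} = \{\varphi(p) : \varphi \in N_{G}\}$ is an
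open half-line, the line $\Rrr$, or $\{0\}$. The last case occurs exactly when
$p$ lies in the span of $G$. Choosing $t > \max(0,\varphi(p))$ yields the face
$G$ of $P$. Choosing $t = \max(0,\varphi(p))$ yields the face $\conv(G,u)$,
$\conv(G,v)$ or $\conv(G,u,v)$, according as $\varphi(p)$ is negative, positive
or zero. This lists all the faces of $P$ that meet $F$ in $G$. Neither $p$ nor
$-p$ lies in the cone over $F$, since $u$ and $v$ are vertices. Hence
$I_{\emptyset} = \Rrr$, and $e$ is an edge.

The polynomial $\widetilde{g}(x) = g(F,x) + x \cdot g(P/e,x)$ has degree at most
$n/2$. Thus it suffices to verify~\eqref{equation_definition} with
$\widetilde{g}(x)$ in place of $g(P,x)$ on both sides. For $G \leq F$ and
$e \leq K \leq P$ put
\begin{align*}
w_{G} & = g(G,x) \cdot (x-1)^{\rho(F)-\rho(G)} ,
&
z_{K} & = g(K/e,x) \cdot (x-1)^{\rho(P)-\rho(K)} .
\end{align*}
We add up the terms on the right-hand side of~\eqref{equation_definition} that
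come from the faces meeting $F$ in $G$. The face $G$ itself contributes
$(x-1) \cdot w_{G}$, and a pyramid over $G$ contributes $w_{G}$. Write
$K = \conv(G,u,v)$.

\noindent
Case 1: The set $I_{G}$ is a half-line. The faces are $G$ and one pyramid over
$G$. Their total contribution is $x \cdot w_{G}$.

\noindent
Case 2: We have $I_{G} = \Rrr$. The faces are $G$, two pyramids over $G$, and
$K$. Since $p$ is not in the span of $G$, the face $K$ is a two-fold pyramid over
$G$, and $K/e$ is combinatorially equivalent to $G$. Thus $K$ contributes
$w_{G}/(x-1) = z_{K}$. The total is
$(x+1) \cdot w_{G} + z_{K} = x \cdot w_{G} + x \cdot z_{K}$.

\noindent
Case 3: We have $I_{G} = \{0\}$. The faces are $G$ and $K$, and $G$ is a facet of
$K$ that misses only the vertices $u$ and $v$. The face $K$ contributes
$w_{G} + x \cdot z_{K}$, by induction if $K<P$ and by the definition of
$\widetilde{g}(x)$ if $K=P$. The total is again $x \cdot w_{G} + x \cdot z_{K}$.

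Each face containing $e$ appears exactly once as $K$ in Cases~2 and~3. Summing
over $G$ and applying~\eqref{equation_definition} to $F$ and to $P/e$, we obtain
\begin{align*}
x \cdot \sum_{G \leq F} w_{G} + x \cdot \sum_{e \leq K \leq P} z_{K}
& =
x^{n+1} \cdot g(F,1/x) + x^{n} \cdot g(P/e,1/x)
=
x^{n+1} \cdot \widetilde{g}(1/x) .
\qedhere
\end{align*}
\end{proof}

The next lemma is a standard consequence of Macaulay's theorem; compare the work
of Bj\"orner, Frankl and Stanley~\cite{BFS}.

\begin{lemma}
\label{lemma_sum}
Let $(p_{k})$ and $(q_{k})$ be $M$-sequences. Set $c_{0}=1$ and
$c_{k} = p_{k}+q_{k-1}$ for $k \geq 1$. If $q_{k} \leq c_{k}$ for all $k$, then
$(c_{k})$ is an $M$-sequence.
\end{lemma}
\begin{proof}
Fix $k \geq 1$. Let $A$ be the initial segment of size $p_{k+1}$ among the
monomials of degree $k+1$ in $y_{1},y_{2},\ldots$. Let $B$ be the initial segment
of size $q_{k}$ among the monomials of degree $k$ in $y_{0},y_{1},\ldots$.
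Replacing a variable by $y_{0}$ never moves a monomial later in the order. Hence
$B$ is the disjoint union of $y_{0} \cdot \partial B$ and the set $B'$ of its
members not divisible by $y_{0}$.

The set $A \cup y_{0} \cdot B$ has $c_{k+1}$ elements, and its shadow is
$\partial A \cup B' \cup y_{0} \cdot \partial B$. Both $\partial A$ and $B'$ are
initial segments among the monomials of degree $k$ in $y_{1},y_{2},\ldots$, so
one contains the other. Theorem~\ref{theorem_Macaulay} now gives
\begin{align*}
\partial_{k+1}(c_{k+1})
& \leq
\max(|\partial A| + |\partial B|, \, |B|)
\leq
\max(p_{k}+q_{k-1}, \, q_{k})
=
c_{k} .
\qedhere
\end{align*}
\end{proof}

\begin{corollary}
\label{corollary_two_vertices}
In the setting of Proposition~\ref{proposition_two_vertices}, if the toric
$g$-vectors of $F$ and $P/e$ are $M$-sequences, then so is the toric $g$-vector
of $P$.
\end{corollary}
\begin{proof}
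Apply Lemma~\ref{lemma_sum} with $p_{k} = g_{k}(F)$ and $q_{k} = g_{k}(P/e)$.
Here $c_{k} = g_{k}(P)$ by Proposition~\ref{proposition_two_vertices}, and
$q_{k} \leq c_{k}$ by Theorem~\ref{theorem_BM}.
\end{proof}

When all the facets are small, we triangulate the boundary without changing the
toric $h$-polynomial. This is the combinatorial form of a small resolution;
see~\cite{Stanley_local} for the behavior of toric $h$-vectors under subdivision.

\begin{proposition}
\label{proposition_small_facets}
If every facet of an $n$-dimensional polytope $P$ has at most $n+1$ vertices,
then the toric $g$-vector of $P$ is an $M$-sequence.
\end{proposition}
\begin{proof}
Up to scaling, the vertices of a facet satisfy at most one affine dependence, and
hence so do the vertices of any proper face. Call a proper face $C$ a
{\em circuit face} if its vertex set is minimally affinely dependent. A proper
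face that is not a simplex contains exactly one circuit face and is an iterated
pyramid over it.

For each circuit face $C$, split its vertices into two sets $Z_{+}(C)$ and
$Z_{-}(C)$ according to the signs in the dependence, naming them so that
$|Z_{+}(C)| \leq |Z_{-}(C)|$. The convex hulls of these two sets have a common
relative interior point. Therefore a face of $P$ contains $Z_{+}(C)$ if and only
if it contains $C$.

Let $\Delta$ consist of the sets of vertices that lie in a proper face and
contain none of the sets $Z_{+}(C)$. Let $\Delta_{G}$ be the restriction of
$\Delta$ to a proper face $G$. If $G$ is a simplex, then $\Delta_{G}$ is this
simplex. If $G$ contains the circuit face $C$, then $\Delta_{G}$ consists of the
sets of vertices of $G$ that do not contain $Z_{+}(C)$. This is one of the two
triangulations of a configuration with a single affine dependence;
see~\cite[Section~2.4]{DRS}. These triangulations agree on common faces by
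construction, so $\Delta$ triangulates the boundary of $P$.

We claim that every proper face $G$, with $\rho = \rho(G)$, satisfies
\begin{align}
\label{equation_small}
\sum_{\tau \in \Delta_{G}} (x-1)^{-|\tau|}
& =
\frac{x^{\rho} \cdot g(G,1/x)}{(x-1)^{\rho}} .
\end{align}
For a simplex this is the binomial theorem. Otherwise let $C$ be the circuit face
of $G$, and put $r = |Z_{+}(C)|$ and $s = |Z_{-}(C)|$. The polytope $C$ is
simplicial with $h$-polynomial
$(1+\cdots+x^{r-1}) \cdot (1+\cdots+x^{s-1})$. Since $r \leq s$, we get
$g(G,x) = g(C,x) = 1+x+\cdots+x^{r-1}$. The face $G$ has $\rho+1$ vertices, so
the left-hand side of~\eqref{equation_small} equals
$(x^{\rho+1}-x^{\rho+1-r})/(x-1)^{\rho+1}$. This proves the claim.

By~\eqref{equation_definition}, the right-hand side of~\eqref{equation_small}
equals $\sum_{E \leq G} g(E,x) \cdot (x-1)^{-\rho(E)}$. M\"obius inversion now
shows that the sum of $(x-1)^{-|\tau|}$ over those $\tau \in \Delta$ whose
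smallest containing face is $G$ equals $g(G,x) \cdot (x-1)^{-\rho(G)}$. Sum over
all proper faces $G$ and multiply by $(x-1)^{n}$. We find that the $h$-polynomial
of the sphere $\Delta$ is the toric $h$-polynomial~\eqref{equation_toric_h} of
$P$. The result follows from Theorem~\ref{theorem_g}.
\end{proof}

\begin{theorem}
\label{theorem_few_vertices}
The toric $g$-vector of an $n$-dimensional polytope with at most $n+4$ vertices
is an $M$-sequence.
\end{theorem}
\begin{proof}
We use induction on $n$, the cases $n \leq 1$ being trivial. Let $P$ be such a
polytope. Each facet has at most $(n-1)+4$ vertices, so the induction hypothesis
applies to it.

If some facet $F$ misses exactly one vertex, then $P$ is a pyramid over $F$ and
$g(P,x) = g(F,x)$. Suppose next that some facet misses exactly two vertices, and
let $e$ be the edge joining them. The vertices of $P/e$ correspond to the
$2$-dimensional faces containing $e$, and no two of these faces share a vertex
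outside $e$. Hence $P/e$ has at most $n+2 = (n-2)+4$ vertices. The induction
hypothesis applies to $P/e$, and Corollary~\ref{corollary_two_vertices} completes
this case. In the remaining case every facet misses at least three vertices. Then
every facet has at most $n+1$ vertices, and
Proposition~\ref{proposition_small_facets} applies.
\end{proof}

\section{Concluding remarks}
\label{section_concluding}

Corollary~\ref{corollary_flag} does not extend to all polytopes. The
$4$-dimensional cyclic polytope with $6$ vertices has toric $g$-vector $(1,1,1)$,
which is not a face vector. Thus Conjecture~\ref{conjecture_Stanley} is the
natural statement in general, and it remains open.

The proof of Theorem~\ref{theorem_few_vertices} stops at $n+5$ vertices because a
facet may then miss exactly three vertices and still have two independent affine
dependences. Such a facet need not have a triangulation
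satisfying~\eqref{equation_small}. The octahedron, for instance, has none, since
each of its triangulations has an interior edge.

\begin{question}
{\em
Is there an analogue of Corollary~\ref{corollary_two_vertices} for a facet that
misses exactly three vertices?
}
\end{question}

Theorem~\ref{theorem_growth} bounds $g_{k+1}$ in terms of $g_{k}$ and $g_{1}$,
whereas Macaulay's bound involves $g_{k}$ alone. This suggests an intermediate
problem.

\begin{question}
{\em
For each $k \geq 2$, is there a constant $c_{k}$ such that every polytope
satisfies $g_{k+1} \leq c_{k} \cdot g_{k}^{(k+1)/k}$?
}
\end{question}

\newcommand{\journal}[6]{{\sc #1,} #2, {\it #3} {\bf #4} (#5), #6.}
\newcommand{\book}[4]{{\sc #1,} ``#2,'' #3, #4.}
\newcommand{\arxiv}[3]{{\sc #1,} #2, {\tt arXiv:#3}.}

\begin{thebibliography}{99}

\bibitem{Adiprasito}
\arxiv{K.\ Adiprasito}
{Combinatorial Lefschetz theorems beyond positivity}{1812.10454}

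\bibitem{Alexandersson}
\arxiv{P.\ Alexandersson}
{Real-rootedness and interlacing for parking functions and Chow polynomials}
{2609.05131}

\bibitem{BBFK}
\journal{G.\ Barthel, J.-P.\ Brasselet, K.-H.\ Fieseler and L.\ Kaup}
{Combinatorial intersection cohomology for fans}
{Tohoku Math.\ J.}{54}{2002}{1--41}

\bibitem{Bayer}
\journal{M.\ M.\ Bayer}
{An upper bound theorem for rational polytopes}
{J.\ Combin.\ Theory Ser.\ A}{83}{1998}{141--145}

\bibitem{Bell_Skandera}
\journal{J.\ Bell and M.\ Skandera}
{Multicomplexes and polynomials with real zeros}
{Discrete Math.}{307}{2007}{668--682}

\bibitem{Bell_Skandera_balanced}
The Bell--Skandera conjecture on balanced simplicial complexes,
preprint (2026), {\tt arXiv:2612.23850}.

\bibitem{Billera_Chan_Liu}
\journal{L.\ J.\ Billera, C.\ S.\ Chan and N.\ Liu}
{Flag complexes, labelled rooted trees, and star shellings}
{Contemp.\ Math.}{223}{1999}{91--102}

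\bibitem{Billera_Nevo}
\arxiv{L.\ J.\ Billera and E.\ Nevo}
{Nonpolytopal nonsimplicial lattice spheres with nonnegative toric $g$-vector}
{1110.0739}

\bibitem{BFS}
\journal{A.\ Bj\"orner, P.\ Frankl and R.\ P.\ Stanley}
{The number of faces of balanced Cohen--Macaulay complexes and a generalized
Macaulay theorem}
{Combinatorica}{7}{1987}{23--34}

\bibitem{Braden}
\journal{T.\ Braden}
{Remarks on the combinatorial intersection cohomology of fans}
{Pure Appl.\ Math.\ Q.}{2}{2006}{1149--1186}
Numbering as in {\tt arXiv:math/0511488}.

\bibitem{Braden_MacPherson}
\journal{T.\ Braden and R.\ MacPherson}
{Intersection homology of toric varieties and a conjecture of Kalai}
{Comment.\ Math.\ Helv.}{74}{1999}{442--455}

\bibitem{Bressler_Lunts}
\journal{P.\ Bressler and V.\ A.\ Lunts}
{Intersection cohomology on nonrational polytopes}
{Compositio Math.}{135}{2003}{245--278}

\bibitem{DRS}
\book{J.\ A.\ De Loera, J.\ Rambau and F.\ Santos}
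{Triangulations: Structures for Algorithms and Applications}{Springer}{2010}

\bibitem{EHR}
\arxiv{R.\ Ehrenborg, G.\ Hetyei and M.\ Readdy}
{The toric $g$-vector of nestohedra}{2511.04815}

\bibitem{FFK}
\journal{P.\ Frankl, Z.\ F\"uredi and G.\ Kalai}
{Shadows of colored complexes}
{Math.\ Scand.}{63}{1988}{169--178}

\bibitem{Hetyei}
\journal{G.\ Hetyei}
{The short toric polynomial}
{Trans.\ Amer.\ Math.\ Soc.}{365}{2013}{1441--1468}

\bibitem{Karu}
\journal{K.\ Karu}
{Hard Lefschetz theorem for nonrational polytopes}
{Invent.\ Math.}{157}{2004}{419--447}

\bibitem{Karu_Xiao}
\journal{K.\ Karu and E.\ Xiao}
{On the anisotropy theorem of Papadakis and Petrotou}
{Algebr.\ Comb.}{6}{2023}{1313--1330}

\bibitem{Papadakis_Petrotou}
\arxiv{S.\ A.\ Papadakis and V.\ Petrotou}
{The characteristic $2$ anisotropicity of simplicial spheres}{2012.09815}

\bibitem{Stanley_g}
\journal{R.\ P.\ Stanley}
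{The number of faces of a simplicial convex polytope}
{Adv.\ Math.}{35}{1980}{236--238}

\bibitem{Stanley_toric}
\journal{R.\ P.\ Stanley}
{Generalized $h$-vectors, intersection cohomology of toric varieties, and
related results}
{Adv.\ Stud.\ Pure Math.}{11}{1987}{187--213}

\bibitem{Stanley_local}
\journal{R.\ P.\ Stanley}
{Subdivisions and local $h$-vectors}
{J.\ Amer.\ Math.\ Soc.}{5}{1992}{805--851}

\bibitem{Xiao}
\arxiv{Q.\ Xiao}
{The real-rootedness of the toric $g$-contribution polynomials}{2609.01086}

\bibitem{Ziegler}
\book{G.\ M.\ Ziegler}{Lectures on Polytopes}{Springer}{1995}

\end{thebibliography}

\end{document}
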